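\documentclass[10pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{claim}[1]
{\par\addvspace{\medskipamount}\noindent\emph{#1.}\em\ \ignorespaces}
{\normalfont\par\addvspace{\medskipamount}}
\def\case#1#2{\medskip\noindent\textbf{#1.\ \ #2}\hskip 1em\ignorespaces}

\def\C{\mathcal C}
\def\K{\mathcal K}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\CAT{\operatorname{CAT}}
\def\Fix{\operatorname{Fix}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\eps{\varepsilon}

\begin{document}

\title[The Tits alternative for Artin groups]
{The Tits alternative for Artin groups\\ and negative curvature of the Artin complex}
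\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Roots, centralizers and subgroups of braid groups are governed by the
Nielsen--Thurston classification. We give a substitute for it in every
irreducible Artin group that is neither of finite nor of affine type:
the Artin complex, whose point stabilizers are the proper parabolic
subgroups, has an invariant $\CAT(-1)$ metric.

Combining this with a study of flats in affine type, we prove the strong
Tits alternative for all Artin groups. Every subgroup either contains a
nonabelian free group or is finitely generated and virtually abelian.

\medskip\noindent
\emph{Key words:} Artin group, Tits alternative, parabolic subgroup,
Nielsen--Thurston classification\\
\emph{MSC:} 20F36, 20F65, 20F67
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Coxeter matrix} of rank $n$ is a symmetric matrix
$(m_{ij})_{1\le i,j\le n}$ with ones on the diagonal and all other entries
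in $\{2,3,\ldots,\infty\}$. Its \emph{Artin group} is
$$
A=\langle s_1,\ldots,s_n\mid \underbrace{s_is_js_i\cdots}_{m_{ij}}
=\underbrace{s_js_is_j\cdots}_{m_{ij}}\quad\mbox{whenever $m_{ij}<\infty$}\rangle .
$$
Adding the relations $s_i^2=1$ gives the \emph{Coxeter group} $W$, and the
kernel of $A\to W$ is the \emph{pure Artin group} $PA$. We call $A$
\emph{irreducible} if the graph joining $i$ to $j$ when $m_{ij}\ge3$ is
connected. An irreducible $A$ is \emph{of finite type} if $W$ is finite,
\emph{of affine type} if $W$ is a cocompact Euclidean reflection group,
and \emph{of indefinite type} otherwise. For $I\subset\{1,\ldots,n\}$ let
$A_I=\langle s_i\mid i\in I\rangle$. The conjugates of $A_I$ are
\emph{parabolic subgroups} of rank $|I|$.

This paper is about the subgroups of Artin groups that contain no
nonabelian free group. We begin by recalling what is known for braid groups
and for some other classes.

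\smallskip
A braid is periodic, reducible or pseudo-Anosov. From this classification
J.~Gonz\'alez-Meneses~\cite{Gon03} deduced that roots of braids are unique up
to conjugacy. E.-K.~Lee and S.-J.~Lee used it to extend that result to
the types $\mathbf B_n$, $\tilde{\mathbf A}_n$ and
$\tilde{\mathbf C}_n$~\cite{LL07}, and to show that the inclusion of the
centralizer of a periodic braid merges no conjugacy classes~\cite{LL08}.
It also underlies the theorem of J.~Birman, A.~Lubotzky, J.~McCarthy and
N.~V.~Ivanov~\cite{BLM83,McC85,Iva92} that a group of mapping classes
contains a nonabelian free group unless it is virtually abelian.
These arguments apply only to Artin groups that can be realized by
mapping classes.

\begin{definition}
A group satisfies the \emph{strong Tits alternative} if each of its subgroups
either contains the free group $F_2$ of rank two, or is finitely generated and
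virtually abelian.
\end{definition}

Whether all Artin groups satisfy it is a well-known problem. In finite type it
follows from linearity, which is due to A.~Cohen and D.~Wales~\cite{CW02} and
to F.~Digne~\cite{Dig03} (see Theorem~\ref{thm:fin}). The Tits alternative
was proved in type FC by A.~Martin and P.~Przytycki~\cite{MP20}, in large type
by D.~Osajda and P.~Przytycki~\cite{OP21}, and in dimension two by
A.~Martin~\cite{Mar24}. Our main result removes all restrictions on the Coxeter
matrix.

\begin{theorem}\label{thm:tits}
Every Artin group satisfies the strong Tits alternative.
\end{theorem}

In the proof, the following complex~\cite{CD95,CMV23} takes the place of
the curves on a surface.

\begin{definition}
Let $\sigma$ be a simplex whose facets are numbered $1,\ldots,n$, and let
$I(x)$ be the set of facets containing $x\in\sigma$. The \emph{Artin complex}
$\C=\C(A)$ is the quotient of $A\times\sigma$ in which $(\alpha,x)$ and
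$(\beta,x)$ are identified when $\alpha^{-1}\beta\in A_{I(x)}$.
\end{definition}

The point stabilizers of $\C$ are exactly the proper parabolic subgroups.
M.~Cumplido, A.~Martin and N.~Vaskou~\cite{CMV23} showed that $\C$ is systolic
in large type.

\begin{theorem}\label{thm:hyp}
If $A$ is of indefinite type, then $\sigma$ can be realized as a compact
hyperbolic simplex so that $\C$ is $\CAT(-1)$. If $A$ is of affine type and
$\sigma$ is the Euclidean Coxeter simplex, then $\C$ is $\CAT(0)$.
\end{theorem}

Thus in indefinite type an element either lies in a proper parabolic subgroup
or translates a unique axis. The elements that are irreducible in the sense of
the next corollary behave like pseudo-Anosov braids. We write $Z(\alpha)$ for
the centralizer of $\alpha$.

\begin{corollary}\label{cor:roots}
Let $A$ be of indefinite type, and let $\alpha\in A$ normalize no nontrivial
proper parabolic subgroup. Then $Z(\alpha^k)=Z(\alpha)$ is infinite cyclic for
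all $k\ne0$. In particular, $\beta^k=\alpha^k$ implies $\beta=\alpha$.
\end{corollary}

Theorem~\ref{thm:hyp} reduces Theorem~\ref{thm:tits} to affine type, where
$\C$ contains many flats. There we show that a nontrivial pure element whose
axis bounds large flats is detected by a homomorphism to an Artin group whose
irreducible factors have smaller rank.

Both theorems rest on a statement about finite type,
Proposition~\ref{prop:key}, which we prove in full in Section~\ref{sec:key}.
Its first part was conjectured by D.~Allcock~\cite{All13}, following
R.~Charney and M.~Davis~\cite{CD95}; see~\cite{Cha04,GH25,PP16} for cases of
small rank. Its second part is what controls the flats. The proof uses the
metrics of W.~Couwenberg, G.~Heckman and E.~Looijenga~\cite{CHL05}, the
shrinkable loops of B.~Bowditch~\cite{Bow95}, and an inequality modelled on
R.~Hamilton's Harnack estimate~\cite{Ham93}. The idea of following a short
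loop through a family of metrics was proposed for braid groups, with another
family, by D.~Panov and A.~Petrunin~\cite{PP26}.

\medskip
We end the introduction with a remark on the recent preprints~\cite{OAI26}.
They treat the $K(\pi,1)$ conjecture and intersections of parabolic subgroups,
and they give an Artin group with no proper cocompact action on a $\CAT(0)$
space. The action in Theorem~\ref{thm:hyp} is cocompact but not proper.
We do not use these preprints.

\section{Preliminaries}

Here we collect facts on parabolic subgroups and on polyhedral complexes,
and we state the key proposition. Our reference for $\CAT(\kappa)$ geometry
is~\cite{BH99}. Geodesics have constant speed, and a \emph{line} is a
nonconstant geodesic defined on $\RR$.

\subsection{Parabolic subgroups}

\begin{theorem}\label{thm:par}
\begin{itemize}
\item[(i)] {\rm\cite{vdL83}} $A_I$ is the Artin group of the submatrix indexed
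by $I$, and $A_I\cap A_J=A_{I\cap J}$.
\item[(ii)] {\rm\cite{BP23}} A parabolic subgroup contained in $A_I$ is a
parabolic subgroup of $A_I$. There is a homomorphic retraction
$PA\to PA\cap A_I$.
\item[(iii)] {\rm\cite{CGGW19}} In finite type, intersections of parabolic
subgroups are parabolic.
\end{itemize}
\end{theorem}

By (i), the face of $\sigma\subset\C$ with stabilizer $A_I$ has link $\C(A_I)$.
If $n\ge3$, or $n=2$ and $m_{12}=\infty$, then $A$ is the colimit of the proper
$A_I$, hence $\C$ is simply connected.

\begin{theorem}\label{thm:fin}
Artin groups of finite type satisfy the strong Tits alternative, and the
virtually abelian subgroups of their pure subgroups are abelian.
\end{theorem}

Indeed, these groups are linear~\cite{CW02,Dig03}, so~\cite{Tit72} applies,
and their solvable subgroups are finitely generated and virtually
abelian~\cite{Lee07}. The pure groups are residually torsion-free
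nilpotent~\cite{Mar12}, so two elements commute if some nonzero powers do.

\subsection{Polyhedral complexes and short loops}

Our complexes have finitely many shapes. Hence they are complete, and a
geodesic of bounded length is a concatenation of a bounded number of
segments, each in one simplex~\cite[I.7]{BH99}. So, if two closed simplices
are at bounded distance, the distance function between them is the minimum of
a subfamily of a fixed finite family of functions. This gives the following.

\begin{lemma}\label{lem:shapes}
In a connected complex with finitely many shapes, the $k$-tuples of closed
simplices whose union has diameter at most $R$ fall into finitely many isometry
types, for the metric induced from the complex.
\end{lemma}

We use this lemma in place of local compactness. We also use that, in a
$\CAT(0)$ complex with finitely many shapes, simplicial isometries are
semisimple and their translation lengths form a discrete set~\cite{Bri99}.

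\begin{definition}
A loop is \emph{shrinkable} if, for some $L<2\pi$, it is null-homotopic
through loops of length at most $L$.
\end{definition}

The next lemma is due to Bowditch~\cite{Bow95} for compact spaces. We include
a proof, following the method of~\cite[Chapter 9]{AKP24}.

\begin{lemma}\label{lem:bow}
Let $Y$ be a complete, locally $\CAT(1)$ length space.
\begin{itemize}
\item[(i)] A shrinkable loop is null-homotopic through loops no longer than
itself.
\item[(ii)] $Y$ is $\CAT(1)$ if and only if all loops of length less than
$2\pi$ are shrinkable.
\end{itemize}
\end{lemma}

\begin{proof}
A local geodesic of length less than $\pi$ lifts to a geodesic in the
$\CAT(1)$ space obtained by gluing a chain of small convex balls along it.
Hence it is the only local geodesic near itself with the same ends, and it
follows small motions of its ends in a Lipschitz manner. By completeness, a
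path $c:[0,1]\to Y$ of length less than $\pi$ therefore determines a unique
continuous family of local geodesics $\gamma_s$ from $c(0)$ to $c(s)$, with
$\gamma_s$ no longer than $c|_{[0,s]}$. Call $\gamma_1$ the
\emph{straightening} of $c$. It depends continuously on $c$, and the paths
$\gamma_s\cdot c|_{[s,1]}$ deform $c$ to it without exceeding the length of $c$.

Given a null-homotopy through loops of length at most $L<2\pi$, replace the
loops by fine inscribed polygons and cut each into two halves of equal length.
Equality of the straightenings of the two halves is an open and closed
condition, so it holds throughout. This gives (i).

Equality also persists when we move the cutting points, as long as both arcs
are shorter than $\pi$. So, if all short loops are shrinkable, local geodesics
of length less than $\pi$ are determined by their ends. They then minimize and
vary continuously, and $Y$ is $\CAT(1)$ by~\cite[II.4.9]{BH99}. The converse
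follows by straightening the two halves of a loop.
\end{proof}

\subsection{Complexified mirrors}\label{sec:X}

Let $W$ be any discrete group generated by reflections of a Euclidean space
$E$. Let $V$ be the complexification of $E$, and let $V^\circ$ be the
complement of the complexified mirrors. Then $\pi_1(V^\circ/W)=A$ and
$\pi_1(V^\circ)=PA$~\cite{vdL83}. Let $X(W)$ be the metric completion of the
universal cover of $V^\circ$. For a reflection subgroup $W'\subset W$,
forgetting the other mirrors gives a $1$-Lipschitz map and a compatible
homomorphism
$$
\rho_{W'}:X(W)\to X(W'),\qquad \rho_{W'}:PA(W)\to PA(W').
$$
When $W'$ is the stabilizer of a point of $V$, the homomorphism shows that
the local fundamental group at that point injects.

If $W$ is finite, irreducible and essential, then $X(W)$ is the Euclidean cone
over a space $\Sigma(W)$, which we equip with its length metric. It is a
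piecewise spherical complex with finitely many shapes: lift the join of the
real and the imaginary Coxeter complexes. In general, the stabilizer of
$x\in X(W)$ is a product $Q_1\times\cdots\times Q_r$ of Artin groups of
finite type, and near $x$ the space $X(W)$ is isometric to the cone
\begin{equation}\label{eq:cone}
T_x=\CC^d\times X_1\times\cdots\times X_r ,
\end{equation}
where $X_j$ is the cone over the space $\Sigma_j$ belonging to $Q_j$.

\begin{proposition}\label{prop:key}
Let $W$ be finite, irreducible and essential.
\begin{itemize}
\item[(i)] $\Sigma(W)$ is $\CAT(1)$.
\item[(ii)] Let $p,p'\in\Sigma(W)$ be at distance $\pi$, and let $u,u'$ be
midpoints of $p$ and $p'$. Then there is a midpoint $v$ of $p$ and $p'$ with
$d(v,u)\le\pi/2$ and $d(v,u')\le\pi/2$.
\end{itemize}
\end{proposition}

We assume this proposition until Section~\ref{sec:key}. By (i) and the
Cartan--Hadamard theorem, every $X(W)$ is $\CAT(0)$.

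The lifts of the closed real chambers form a copy of the cone over $\C$ if $W$
is finite, and of $\C$ itself if $W$ is affine; here $\sigma$ is the Coxeter
simplex. The map $z\mapsto\Re z$ lifts to a $1$-Lipschitz retraction of $X(W)$
onto this copy (see~\cite{CD95,All13}). So the copy is convex. In particular,
$\C$ is $\CAT(1)$ in finite type and $\CAT(0)$ in affine type.

\section{Proof of Theorem~\ref{thm:hyp}}

Let $B$ be the matrix with zero diagonal and entries
$b_{ij}=\cos(\pi/m_{ij})$ for $i\ne j$, and let $\mu$ be its largest
eigenvalue. An irreducible $A$ is of finite, affine or indefinite type
according as $\mu<1$, $\mu=1$ or $\mu>1$. Put $G_t=1-tB$, and call $t$
\emph{admissible} if $0<t\le1$ and $t\mu<1$.

For admissible $t$, take a basis $e_1,\ldots,e_n$ of $\RR^n$ with Gram matrix
$G_t$. Let $\sigma_t$ be the spherical simplex cut out by the inequalities
$\langle x,e_i\rangle\ge0$. We identify it with $\sigma$ by using the
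$\langle x,e_i\rangle$ as homogeneous coordinates. Let $\C_t$ be the Artin
complex with the resulting metric. The first lemma says that $\C_t$ shrinks as
$t$ grows.

\begin{lemma}\label{lem:shrink}
Let $t$ and $t+\eps$ lie in a compact interval of admissible numbers, with
$\eps>0$ small. There is a $(1+O(\eps^2))$-Lipschitz map
$\phi:\sigma_t\to\sigma_{t+\eps}$ sending each closed face into itself.
As a self-map of $\sigma_t$, it is homotopic to the identity through
$(1+O(\eps))$-Lipschitz maps with the same property.
\end{lemma}

\begin{proof}
Let $\omega_1,\ldots,\omega_n$ be the dual basis. Since
$\langle e_i,e_j\rangle\le0$ for $i\ne j$, each $\omega_j$ is a nonnegative
combination of the $e_i$. Put $e_1'=e_1-\frac\eps2\sum_jb_{1j}\omega_j$, and
$e_i'=e_i$ for $i>1$. Then $\langle e_i',e_j'\rangle\le0$ for $i\ne j$, and
$\langle x,e_i'\rangle\le\langle x,e_i\rangle$ for $x\in\sigma_t$.

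Let $x'$ be the nearest point to $x\in\sigma_t$ in the cone defined by the
$e_i'$. Then $x'=x+\sum c_ie_i'$, where $c_i\ge0$, and $c_i=0$ if
$\langle x',e_i'\rangle>0$. Consequently, if $\langle x',e_i'\rangle>0$, then
$\langle x',e_i'\rangle\le\langle x,e_i'\rangle\le\langle x,e_i\rangle$.
So $x\mapsto x'$ sends each facet into the corresponding facet. This map is
$1$-Lipschitz. Moreover $|x'|^2=1-|x-x'|^2=1-O(\eps^2)$, so normalizing $x'$
costs only a factor $1+O(\eps^2)$.

Do the same for the indices $2,\ldots,n$ in turn. The final Gram matrix is
$G_{t+\eps}+O(\eps^2)$, and a linear correction gives $\phi$. For the homotopy,
interpolate linearly in the cone and normalize.
\end{proof}

\begin{proposition}\label{prop:t}
For every Artin group and every admissible $t$, the complex $\C_t$ is
$\CAT(1)$.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=1$ the complex is a discrete set, and for a
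reducible group it is a spherical join. So let $A$ be irreducible with $n\ge2$.
The links of $\C_t$ are the complexes $\C_t(A_I)$. Hence $\C_t$ is locally
$\CAT(1)$ for all admissible $t$.

Let $c$ be a loop of length less than $2\pi$ in $\C_{t_0}$. By
Lemma~\ref{lem:bow} we must show that it is shrinkable. We may assume that it
is a polygon with each side in a simplex.

\begin{claim}{Claim}
There is an admissible $t_1\ge t_0$ such that every loop of length less than
$2\pi$ in $\C_{t_1}$ that runs through the same sequence of closed simplices as
$c$ is shrinkable.
\end{claim}

\begin{proof}[Proof of Claim]
In finite type take $t_1=1$; then $\C_1$ is $\CAT(1)$ by Section~\ref{sec:X}.
Otherwise $\mu\ge1$ and $\C$ is simply connected. After straightening its
sides, such a loop is null-homotopic through polygons with at most $N$ sides,
each in a simplex, where $N$ depends only on $c$. As $t\to1/\mu$, the matrix
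$(1-t\mu)G_t^{-1}$ tends to the projection onto the Perron eigenvector of $B$,
whose entries are positive. Thus the diameter of $\sigma_t$ tends to zero, and
it suffices to make it less than $\pi/N$.
\end{proof}

Divide $[t_0,t_1]$ into steps of length $\eps$. The maps of
Lemma~\ref{lem:shrink} preserve faces, so they extend equivariantly to $\C$.
Let $c_0=c$, and let $c_{i+1}=\phi(c_i)$, a loop in $\C_{t_0+(i+1)\eps}$.
In total, the length grows at most by a factor $1+O(\eps)$. So for small $\eps$
all these lengths are bounded by a number $L<2\pi$ independent of $\eps$.
The last loop is shrinkable by the claim.

If $c_{i+1}$ is shrinkable, then by Lemma~\ref{lem:bow}~(i) it is
null-homotopic through loops of length at most $L$. In $\C_{t_0+i\eps}$ these
loops have length at most $L(1+O(\eps))<2\pi$. The same bound holds for the
homotopy from $c_i$ to $c_{i+1}$. Hence $c_i$ is shrinkable, and eventually
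so is $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
The affine case was settled in Section~\ref{sec:X}. Let $\mu>1$. By the
Perron--Frobenius theorem, $\mu$ is a simple eigenvalue and exceeds the
eigenvalues of all proper principal submatrices of $B$. Take $t\le1$ slightly
larger than $1/\mu$. Then $G_t$ has signature $(n-1,1)$, its off-diagonal
entries are nonpositive, and its proper principal submatrices are positive
definite. So it is the Gram matrix of a compact hyperbolic simplex. With this
metric on $\sigma$, the links of $\C$ are the complexes $\C_t(A_I)$, which are
$\CAT(1)$ by Proposition~\ref{prop:t}. Since $\C$ is simply connected, it is
$\CAT(-1)$.
\end{proof}

The first assertion of the next lemma is also the subject of one of the
preprints~\cite{OAI26}. We derive it by the argument that was used for large
type in~\cite{CMV23}.

\begin{lemma}\label{lem:int}
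In any Artin group, intersections of parabolic subgroups are parabolic.
If each finitely generated subgroup of $H\subset A$ lies in a proper parabolic
subgroup, then so does $H$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:par}~(ii), ranks increase strictly along a chain of
parabolic subgroups. So it is enough to intersect two proper ones. By
induction on $n$ and Theorem~\ref{thm:par}~(iii), we may assume that $A$ is of
affine or indefinite type. The common stabilizer of two points of $\C$ fixes
the geodesic between them. Hence it equals $P_0\cap\cdots\cap P_k$, where the
$P_i$ are the stabilizers of the successive open simplices on this geodesic.
Consecutive $P_i$ are nested. The induction hypothesis and
Theorem~\ref{thm:par}~(ii) now show, for $i=0,\ldots,k$ in turn, that
$P_0\cap\cdots\cap P_i$ is a parabolic subgroup of $P_i$.

It follows that each subgroup lies in a smallest parabolic subgroup. Choose a
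finitely generated subgroup of $H$ for which this has maximal rank. That
parabolic subgroup contains $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:roots}]
The element $\alpha$ fixes no point of $\C$, so it has an axis, and this is the
only axis of $\alpha^k$. The pointwise stabilizer of the axis is a proper
parabolic subgroup normalized by $\alpha$, hence trivial. Therefore
$Z(\alpha^k)$ acts faithfully on the axis as a discrete group of translations.
\end{proof}

\section{Flats in affine type}\label{sec:aff}

In this section $A$ is of affine type and $X=X(W)$. A \emph{root} of a
reflection subgroup of $W$ is a normal vector of one of its mirrors. The roots
of a group $Q_j$ as in~\eqref{eq:cone} are those of its image in $W$. Two such
groups are \emph{orthogonal} if their roots are.

\subsection{Pins of a geodesic}

We consider geodesics in $X$ and in the cones~\eqref{eq:cone}. The following
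definition records the strata around which a geodesic is caught. It is
inductive, because the points of $X_j$ other than the apex have stabilizers of
smaller rank.

\begin{definition}
Let $x$ be an interior point of a geodesic $\gamma$. Let $\ell_j$ be the
projection to $X_j$ of the tangent line of $\gamma$ in $T_x$. If $\ell_j$ is
not constant, it is a line through the apex whose ends $p_j,p_j'\in\Sigma_j$
satisfy $d(p_j,p_j')\ge\pi$. The \emph{pins} of $\gamma$ at $x$ are the
following groups, for all such $j$:
\begin{itemize}
\item[(i)] the group $Q_j$, if $d(p_j,p_j')>\pi$;
\item[(ii)] all pins of lines in $X_j$ that are parallel to $\ell_j$ and miss
the apex, if $d(p_j,p_j')=\pi$.
\end{itemize}
\end{definition}

The lines in (ii) are the lines parallel to $\ell_j$ in the half-planes spanned
by $\ell_j$ and a midpoint of $p_j$ and $p_j'$. In case (i) no other line is
parallel to $\ell_j$.

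\begin{lemma}\label{lem:pin}
\begin{itemize}
\item[(i)] If $Q$ is a pin of $\gamma$ at $x$, then $\gamma\cap\Fix(Q)=\{x\}$.
\item[(ii)] Parallel lines in a cone $T_x$ have the same pins, and these are
finite in number.
\item[(iii)] Let parallel segments $\gamma_s$ sweep out a flat strip. For small
$s$, the pins of $\gamma_0$ at an interior point $x$ are exactly the pins of
$\gamma_s$ at points near $x$.
\item[(iv)] If a reflection subgroup $W'$ contains the images of all pins of
$\gamma$, then $\rho_{W'}\circ\gamma$ is a geodesic with the same speed.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the largest rank of a factor $X_j$ that occurs. Each
statement can be checked in the cones $T_x$, one factor at a time.

(i)\ \ Since $\Fix(Q)$ is convex, it suffices to show that $Q$ fixes neither
half of $\ell_j$. The group $Q_j$ fixes only the apex of $X_j$. If $Q$ is a pin
of a parallel line $\ell'$ and fixes a half of $\ell_j$, then by convexity it
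fixes a ray of $\ell'$, contrary to the induction hypothesis.

(ii), (iii)\ \ Near $x$ the strip is a half-plane in $T_x$. It meets finitely
many cells, so the line at height $s$ in it has pins only within distance
$O(s)$ of $x$. Thus (ii) for $T_x$ implies (iii) at $x$.

To prove (ii), take two lines in $X_j$ that are parallel to $\ell_j$ and miss
the apex. Let $u$ and $u'$ be the corresponding midpoints. By
Proposition~\ref{prop:key}~(ii) there is a third such line, whose midpoint $v$
is within $\pi/2$ of both. The flat strips joining it to the first two lines
miss the apex. By the induction hypothesis (iii) holds at all their points, so
the set of pins is constant across both strips. It is finite because a line
meets finitely many cells.

(iv)\ \ On $T_x$ the map $\rho_{W'}$ is a product of maps of the factors. If
$Q_j$ is a pin, the $j$-th map is an isometry. Otherwise $\ell_j$ is constant
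or is a limit of parallel lines missing the apex. By induction their images are
local geodesics, hence geodesics, and so is the limit.
\end{proof}

\begin{lemma}\label{lem:chord}
Let $\Pi$ be an open convex subset of $\RR^2$, isometrically embedded in $X$
or in a cone $T_x$. Let $Q$ be a pin of a segment in $\Pi$.
\begin{itemize}
\item[(i)] The set $e_Q=\Pi\cap\Fix(Q)$ is the intersection of $\Pi$ with a
straight line, and $Q$ is a pin of every segment that crosses $e_Q$
transversally.
\item[(ii)] If $Q'$ is another such pin, and $e_Q$ and $e_{Q'}$ cross
transversally, then $Q$ and $Q'$ are orthogonal.
\end{itemize}
\end{lemma}

\begin{proof}
(i)\ \ By Lemma~\ref{lem:pin}~(i) and (iii), each nearby parallel segment has
$Q$ as a pin and meets the closed convex set $e_Q$ in one point. So $e_Q$ lies
on a straight line. By (iii) again, the points of this line in $\Pi$ at which
$Q$ is a pin of the parallel segment form an open and closed set. At all but a
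discrete set of points $y\in e_Q$, the direction of $e_Q$ lies in the factor
$\CC^d$ of $T_y$. There all transversal directions have the same projections to
the $X_j$, up to scale, and hence the same pins. Lemma~\ref{lem:pin}~(iii)
extends this to the remaining points.

(ii)\ \ Let $y$ be the crossing point. If $Q$ and $Q'$ lie in different factors
of its stabilizer, they are orthogonal. Suppose that both lie in $Q_j$. The
projection to $X_j$ of the tangent plane of $\Pi$ is injective, since a
direction in its kernel would be fixed by both $Q$ and $Q'$. A projection of a
flat in a product of $\CAT(0)$ spaces is a flat, for another Euclidean
structure. So we obtain a flat plane through the apex of $X_j$.

Apply Proposition~\ref{prop:key}~(ii) to four equally spaced points $p,u,p',u'$
of its unit circle. The point $v$ is at distance exactly $\pi/2$ from all four,
so there is a parallel plane $\Pi'$ through $v$. By Lemma~\ref{lem:pin}~(ii),
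$Q$ and $Q'$ are pins of lines in $\Pi'$. By convexity of the fixed sets, their
fixed lines in $\Pi'$ are parallel to the original ones. So they cross, at a
point whose stabilizer has smaller rank than $Q_j$. We conclude by induction.
\end{proof}

\subsection{Elements whose axes bound no large flats}

For a proper linear subspace $U$ spanned by roots, let $W_U\subset W$ be
generated by the reflections with roots in $U$. There are finitely many such
$U$, and each $W_U$ is a product of affine Coxeter groups of rank less than $n$.

\begin{definition}
Let $\K\subset PA$ be the intersection of the kernels of the homomorphisms
$\rho_{W'}$, where $W'$ runs over the groups $W_U$ and the stabilizers of the
points of $E$.
\end{definition}

\begin{proposition}\label{prop:aff}
Let $1\ne\alpha\in\K$. Then $\alpha$ has an axis in $\C$. For each axis $\ell$
there is $R$ such that no flat square of side $R$ in $\C$ has a side on $\ell$.
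\end{proposition}

\begin{proof}
A point stabilizer in $PA$ is mapped injectively by one of the $\rho_{W'}$.
So $\alpha$ fixes no point and has an axis $\ell$. It permutes the pins of
$\ell$ by conjugation. There are finitely many orbits, say $N$, and since
$\alpha$ is pure, the pins in an orbit have the same roots.

\begin{claim}{Claim}
The roots of the pins of $\ell$ span $E$, and the pins cannot be divided into
two nonempty classes orthogonal to each other.
\end{claim}

\begin{proof}[Proof of Claim]
Otherwise these roots lie in $U\cup U'$, where $U$ and $U'$ are orthogonal
proper subspaces spanned by roots, possibly zero. Let $W'=W_U\times W_{U'}$.
By Lemma~\ref{lem:pin}~(iv), $\rho_{W'}(\ell)$ is a line, and
$\rho_{W'}(\alpha)$ translates it. But $PA(W')=PA(W_U)\times PA(W_{U'})$, so
$\rho_{W'}(\alpha)=1$.
\end{proof}

Suppose that there are flat squares $\Pi_k$ on $\ell$ with sides tending to
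infinity. After translating them by powers of $\alpha$, we may assume that their
bases exhaust $\ell$. Let $Q$ be a pin of $\ell$. By Lemmas~\ref{lem:pin}~(iii)
and~\ref{lem:chord}, for large $k$ a chord $e_Q$ of $\Pi_k$ issues from the
point $\ell\cap\Fix(Q)$. Let $\theta_k(Q)$ be its angle with the direction in
which $\alpha$ translates. Pass to a subsequence so that
$\theta_k(Q)\to\theta(Q)$ for all $Q$.

If $Q$ precedes $Q'$ on $\ell$ and they are not orthogonal, then their chords
do not cross, by Lemma~\ref{lem:chord}~(ii). Hence $\theta(Q)\ge\theta(Q')$.
It follows that $\theta(\alpha^iQ\alpha^{-i})$ decreases to a limit as
$i\to\infty$, and that non-orthogonal pins give the same limit. By the claim,
the limit is one angle $\theta_\infty$ for all $Q$. So, given $\eps>0$, there
are a period of $\ell$ and a square $\Pi_k$ such that all $N$ chords issuing
from this period have angles within $\eps$ of $\theta_\infty$.

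Let $f:\Pi_k\to E$ be the natural projection. It is a piecewise linear
isometry. By Lemma~\ref{lem:pin}~(iv) with $W'=1$, it is smooth across the edges
that carry no pin. Let $w$ be the unit vector of angle $\theta_\infty$. Follow
the unit vector $df(w)$ along a generic segment parallel and close to the chosen
period. On $e_Q$, the derivative of $f$ in the direction of $e_Q$ is continuous
and orthogonal to the roots of $Q$. So at $e_Q$ the vector $df(w)$ jumps by at
most $2\eps$, and it is within $\eps$ of the orthogonal complement of these
roots. Thus one unit vector is within $(2N+1)\eps$ of all these complements.
For small $\eps$ this contradicts the claim.
\end{proof}

\begin{corollary}\label{cor:aff}
Let $H\subset A$ contain a nontrivial element of $\K$, and suppose that $H$
does not contain $F_2$. Then a subgroup of finite index in $H$ fixes a point of
the visual boundary of $\C$.
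\end{corollary}

\begin{proof}
Let $\alpha\in H$, $\ell$ and $R$ be as in Proposition~\ref{prop:aff}. Take two
points at distance $R$ from $\ell$ whose projections to $\ell$ are $R$ apart.
Their distance is at least $R$, and equality would give a flat square. By
Lemma~\ref{lem:shapes} it is at least $(1+\eps)R$ for a fixed $\eps>0$. By
convexity, this bound becomes $(1+k\eps)R$ for points at distance at least $kR$
from $\ell$, where $k\ge1$. So a path outside the $kR$-neighborhood of $\ell$
whose ends project $d$ apart has length at least $(1+k\eps)(d-R)$. Therefore
$\ell$ is a Morse geodesic, and it is strongly contracting by~\cite{Cas20}.

Two isometries of a $\CAT(0)$ space whose axes are strongly contracting and have
no common end generate a group containing $F_2$~\cite[Section 5]{BF09}. Hence
any two $H$-translates of the pair of ends of $\ell$ intersect. Such a family
of pairs either has a common point or involves only three points. In both cases
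$H$ has a finite orbit.
\end{proof}

\section{Proof of Theorem~\ref{thm:tits}}

We use induction on $n$. The strong Tits alternative passes to finite direct
products. So, by Theorem~\ref{thm:fin}, we may assume that $A$ is of affine or
indefinite type. Let $H$ be a subgroup that does not contain $F_2$. Then no
quotient of $H$ contains $F_2$. We first show that $H$ is virtually abelian.
For this we may pass to subgroups of finite index, so we assume $H\subset PA$.

\case{Case 1}{$A$ is of indefinite type.}
By Theorem~\ref{thm:hyp} and the classification of actions on hyperbolic
spaces~\cite{Gro87}, either $H$ has a bounded orbit in $\C$, or a subgroup of
index at most two fixes a point $\xi$ at infinity. In the first case $H$ fixes
a point, so it lies in a proper parabolic subgroup and the induction hypothesis
applies.

In the second case we may assume that $H$ fixes $\xi$. Let $b:H\to\RR$ be the
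Busemann homomorphism. Since $\C$ is $\CAT(-1)$, finitely many elements of
$\ker b$ move the far points of a ray to $\xi$ arbitrarily little. They then fix
a vertex at which such a point has its largest barycentric coordinate. By
Lemma~\ref{lem:int}, $\ker b$ lies in a proper parabolic subgroup $Q$. Let
$\rho:PA\to PA\cap Q$ be a retraction. Then $(\rho,b):H\to Q\times\RR$ is
injective, and $\rho(H)$ is virtually abelian by induction. So $H$ is virtually
abelian.

\case{Case 2}{$A$ is of affine type.}
For finite $W'$ the group $\rho_{W'}(H)$ is abelian, by
Theorem~\ref{thm:fin}. The finitely many groups $\rho_{W_U}(H)$ are virtually
abelian by induction, and we may assume that they are abelian. Then
$[H,H]\subset\K$. If $H$ is not abelian, Corollary~\ref{cor:aff} allows us to
assume that $H$ fixes a point $\xi$ at infinity. Let $b$ be the Busemann
homomorphism.

Suppose that $1\ne\alpha\in[H,H]$. The ray from a point of an axis of $\alpha$
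to $\xi$ lies in the union of the axes of $\alpha$. By
Proposition~\ref{prop:aff} no axis bounds a flat half-plane, so $\xi$ is an end
of the axis. Then $b(\alpha)\ne0$, which is impossible in $[H,H]$. So $H$ is
abelian.

\medskip
It remains to show that an abelian subgroup $H$ of $A$ is finitely generated.
Translation length on $\C$ is a seminorm on $H$. Let $H_0$ be its kernel.
Finitely many commuting elliptic isometries have a common fixed point. So $H_0$
lies in a proper parabolic subgroup by Lemma~\ref{lem:int}, and it is finitely
generated by induction. By the flat torus theorem, the torsion-free group
$H/H_0$ has rank at most $\dim\C$, and translation length extends to a Euclidean
norm on $(H/H_0)\otimes\RR$. Since translation lengths form a discrete set,
$H/H_0$ is a lattice. This completes the proof.\qed

\section{Proof of Proposition~\ref{prop:key}}\label{sec:key}

The plan is the same as for Proposition~\ref{prop:t}: we shrink $\Sigma(W)$
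monotonically through locally $\CAT(1)$ metrics. Here the family of metrics is
known, and the work lies in proving that it shrinks.

\subsection{Dunkl metrics}

Let $W$ be finite, irreducible and essential on $V=\CC^n$, with Coxeter number
$h$. For a mirror $H$, let $\alpha_H$ be a linear equation of $H$ and let
$\pi_H$ be the orthogonal projection onto $H^\perp$. Then $\sum\pi_H=h/2$. Put
$\delta=\prod\alpha_H$. For tangent vectors at $z\in V^\circ$ and
$0\le\lambda\le1$, define
$$
a*b=\frac2h\sum_H\frac{\alpha_H(a)}{\alpha_H(z)}\,\pi_Hb,\qquad
\nabla_ab=\partial_ab-\lambda\,a*b,\qquad \kappa=\frac{2\lambda}h .
$$
The product is commutative, and its unit is the Euler field $e$. We call
$\nabla$ the \emph{Dunkl connection} with parameter $\kappa$.

\begin{theorem}[{\cite[Sections 2 and 3]{CHL05}}]\label{thm:chl}
The connection $\nabla$ is flat and torsion-free. There are $W$-invariant
parallel Hermitian forms $g=g_\lambda$ on $V^\circ$, real analytic in
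$\lambda\in[0,1]$, such that $g_0$ is the standard form. For $\lambda<1$, the
form $g_\lambda$ is positive definite and the holonomy representation of $A$ is
irreducible. If $n\ge2$, then $g_1$ is positive semidefinite with kernel
$\CC e$.
\end{theorem}

Let $\lambda<1$, and write $|a|^2=g(a,a)$. The field $F=e/(1-\lambda)$ satisfies
$\nabla F=1$. So it is the position vector in flat coordinates, $g$ is a cone
metric, and $\Phi=\Phi_\lambda=|F|^2$ is a K\"ahler potential. The form
$\delta^{-\kappa}dz_1\wedge\cdots\wedge dz_n$ is parallel, hence
\begin{equation}\label{eq:det}
\det g=\mathrm{const}\cdot|\delta|^{-2\kappa}.
\end{equation}

Let $z_0\ne0$ have stabilizer $W'=\prod W_j$, and write
$V=V_0\oplus\bigoplus V_j$ accordingly. Let $\hat\nabla$ be the product of the
trivial connection on $V_0$ and the Dunkl connections of the $W_j$ with the same
$\kappa$. The Coxeter numbers satisfy $h_j<h$, so $\lambda_j=\kappa h_j/2<1$
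even for $\lambda=1$. The local product structure is found in~\cite{CHL05}.
We prove it because we need its dependence on $\lambda$.

\begin{lemma}\label{lem:chart}
Near $z_0$ there are $W'$-equivariant holomorphic coordinates, depending
analytically on $\lambda\in[0,1]$, in which $\nabla=\hat\nabla$. In these
coordinates $g=g'\oplus\bigoplus c_jg_j$, where $g'$ is a constant form on
$V_0$, $g_j$ is the form belonging to $W_j$, and $c_j>0$.
\end{lemma}

\begin{proof}
Put $y=z-z_0$. Write $\hat\nabla=d-\Omega$ and $\nabla=d-\Omega-\Theta$, with
$\Theta$ holomorphic near $y=0$. The contraction of $\Omega$ with the field
$y$ is $N=0\oplus\bigoplus\lambda_j$, and the eigenvalues of
$\operatorname{ad}N$ lie in $(-1,1)$. Hence the equation
$$
\partial_yG=[N,G]-G\,\Theta(y),\qquad G(0)=1,
$$
has a unique power series solution $G=\sum G_m$, which converges. The form of
the connection $G\nabla G^{-1}$ also has contraction $N$. By flatness, its part
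$\Omega_m$ of degree $m\ge1$ satisfies $m\Omega_m=[N,\Omega_m]$, and so
vanishes. Thus $G\nabla G^{-1}=\hat\nabla$.

As $\nabla$ is torsion-free, $G\,dy$ is $\hat\nabla$-closed. By Cartan's formula
it equals $\hat\nabla\tau$, where $\tau=\sum(m+1-N)^{-1}G_my$. The field
$Z=G^{-1}(1-N)\tau=y+O(|y|^2)$ has the parallel derivative $G^{-1}(1-N)G$, so
its flow preserves $\nabla$. By Poincar\'e's theorem, a unique change of
coordinates tangent to the identity linearizes $Z$. By uniqueness it is
equivariant, so it preserves the mirrors. In the new coordinates $\nabla$ is
invariant under homotheties. It therefore equals the limit of its rescalings,
which is $\hat\nabla$. Every step is analytic in $\lambda$. The formula for $g$
follows from the irreducibility of the holonomy of each $W_j$.
\end{proof}

By induction, the completion of $(V^\circ,g)$ is $V$ for $\lambda<1$. Let $r_m$
be the $g$-distance to the set of points whose stabilizer has rank at least $m$,
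truncated at $1$. Put $r=r_1$ and $r_{n+1}=1$. Cover the unit sphere by finitely
many charts, and use homogeneity and induction on $n$. This gives constants
$c,C>0$ such that $|\delta|\ge c\,r^C$, and such that the product structure at
a point with stabilizer of rank $m$ extends to the ball of radius $c\,r_{m+1}$.

A dot denotes $\partial/\partial\lambda$. Define a Hermitian endomorphism field
$T$ by $\dot g=-g(T\cdot,\cdot)$. Let $\nabla'$ and $\nabla''$ be the $(1,0)$
and $(0,1)$ parts of $\nabla$. Differentiating $\nabla g=0$ gives\begin{equation}\label{eq:T}
(\nabla'_aT)\,b=a*b .
\end{equation}
In particular $T$ is pluriharmonic, and $T(\zeta z)=T(z)+\log|\zeta|^2$.

Near a generic point of a mirror, Lemma~\ref{lem:chart} gives
$g=|dx|^2+|dw|^2$. Here $x\in\CC^{n-1}$, $w=y^{1-\kappa}$, and $y$ is an odd
holomorphic equation of the mirror. Both $\dot x$ and
$\dot w/w+\frac2h\log y$ are holomorphic in $(x,y^2)$. Hence
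\begin{equation}\label{eq:log}
T=c_0\log|w|^2\,\pi+O(1),\qquad c_0>0,
\end{equation}
where $\pi$ is the projection onto the $w$-direction. The largest eigenvalue of
$T$ is plurisubharmonic on $V^\circ$. By~\eqref{eq:log} it extends across the
generic points of the mirrors, hence to all of $V$. So it is locally bounded
above. By~\eqref{eq:det}, $\tr T=\frac2h\log|\delta|^2+\mathrm{const}$.
Therefore
\begin{equation}\label{eq:Tbound}
|T|\le C\bigl(1+\log(1+\Phi)+\bigl|\log|\delta|\bigr|\bigr)
\le C'\bigl(1+\log(1+\Phi)+|\log r|\bigr).
\end{equation}
The constants are locally uniform in $\lambda<1$, by the maximum principle on
discs with boundary in $V^\circ$.

\subsection{A Harnack inequality}

Put $q(a)=g(a*a,e)$. Let $c(\lambda)$ be the infimum of $|a|^2-\Re q(a)$ over
all unit vectors $a$ tangent to the level sets of $\Phi$ in $V^\circ$.

\begin{lemma}\label{lem:harnack}
We have $|q(a)|\le|a|^2$ for $0\le\lambda<1$. If $\lambda$ is irrational, then
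$c(\lambda)>0$.
\end{lemma}

\begin{proof}
Both statements are clear for $n=1$, and by continuity we may assume that
$\lambda>0$. Let $\Delta=\sum\nabla_i'\nabla_i''$ be the Laplacian of $g$. The
letter $P$ stands for bounds of the form $C(1+\Phi)^C$. Since $\log|\delta|$ is
harmonic, the mirrors can be ignored when the maximum principle is applied to a
function that is locally bounded above on $V$.

We use two auxiliary functions. The first is $\psi=(C'+\Phi)^C$, with $C$ as
large as required and $C'$ so large that $\Delta\psi\le\psi/2$. The second is
$\chi=\Phi_{\lambda'}$ for a fixed $\lambda'\in(\lambda,1)$. By~\eqref{eq:det}
and the inequality of arithmetic and geometric means,
$\Delta\chi\ge c|\delta|^{-\eps}$ for some $\eps>0$.

By~\eqref{eq:Tbound}, $(1-\Delta)(C\psi-\chi)\ge|T|$ for large $C$. Solving
Dirichlet problems on an invariant exhaustion of $V^\circ$, we obtain a Hermitian
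endomorphism field $S$, invariant under $W$ and the unit scalars, such that
$$
S-\Delta S=T,\qquad |S|\le P .
$$
Then $U=S-T$ satisfies $\Delta U=U$ and $\nabla'\nabla''U=\nabla'\nabla''S$.
Define
$$
K(a,b)=g\bigl((\nabla'_b\nabla''_bU)a,a\bigr)
-\Re g\bigl((\nabla'_a\nabla''_bU)a,b\bigr).
$$
Let $k$ be the pointwise minimum of $K(a,b)$ over the pairs that are orthonormal
for $\Re g$. For parallel $a$ and $b$ we have $\Delta K(a,b)=K(a,b)$. Hence
$\Delta k\le k$ in the weak sense.

\begin{claim}{Claim 1}
If $v\ge0$ is subharmonic on $V^\circ$ and $v\le P/r_2$, then $v\le P$.
\end{claim}

\begin{proof}[Proof of Claim 1]
Suppose that $v\le P/r_m$ with $2\le m\le n$. We show that $v\le P/r_{m+1}$.
Only points where $r_m$ is much smaller than $r_{m+1}$ need attention. Such a
point lies on the slice $x=0$ of a product chart $\{|x|\le s,\ \varrho\le s\}$.
Here $s$ is comparable to $r_{m+1}$, $x\in\CC^{n-m}$, and $\varrho=r_m$ is the
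radius of a cone of real dimension $2m\ge4$. Rescale $s$ to $1$. For large $C$
the function
$$
|x|^2/\varrho-C\varrho+2C
$$
is superharmonic, and it is at least $1/\varrho$ on the boundary of the chart.
The axis $\varrho=0$ can be ignored, because $\varrho^{2-2m}$ is harmonic and
grows faster than $1/\varrho$. So, in the original scale, $v\le P/s$ on the
slice $x=0$.
\end{proof}

\begin{claim}{Claim 2}
We have $|\nabla S|\le P$ and $k\ge0$.
\end{claim}

\begin{proof}[Proof of Claim 2]
Consider a chart $(x,w)$ around a generic point of a mirror, of radius $s$
comparable to $r_2$. The error term in~\eqref{eq:log} is harmonic, and it is
bounded by $P(1+|\log s|)$ by the maximum principle on the $w$-discs.
Translations and reflections in $x$ are isometries. So the maximum principle
gives the usual interior estimates $|\partial_x^iS|\le Ps^{-i}$. What remains is
the two-dimensional equation
\begin{equation}\label{eq:2d}
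\partial_w\bar\partial_wS=S-T-\Delta_xS .
\end{equation}
Modulo the reflection, $w$ ranges over a cone of angle $2\pi\beta$, where
$\beta=(1-\kappa)/2<1/2$. The entries of $S$ have the monodromy of $1$, $w$ or
$\bar w$. The bounded harmonic Fourier modes with these monodromies are constant
or vanish to order at least $\min(1,1/\beta-1)=1$. Hence the interior gradient
estimate holds for~\eqref{eq:2d} up to the vertex, and $|\nabla S|\le P/s$.
Outside these charts $r$ is comparable to $r_2$, and the Euclidean estimates
apply. Thus $|\nabla S|\le P/r_2$ everywhere.

We have $\Delta|\nabla S|\ge-|\nabla T|$. If $t_0$ is the least eigenvalue of
$T$, then $\Delta\tr e^{\eta T}\ge c\,e^{\eta t_0}|\nabla T|^2$ for $\eta>0$.
Moreover $2|\nabla T|\le e^{\eta t_0}|\nabla T|^2+e^{-\eta t_0}$, and
$e^{-\eta t_0}\le P|\delta|^{-C\eta}$. So, for small $\eta$ and large $C$, the
function $|\nabla S|+C(\tr e^{\eta T}+\chi+\psi)$ is subharmonic. Claim~1 now
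gives $|\nabla S|\le P$.

Apply the estimates of the first paragraph to $\partial_xS$ in place of $S$.
They give $|\nabla\partial_xS|\le P/s$. By~\eqref{eq:2d} and~\eqref{eq:log},
in the chart
\begin{equation}\label{eq:K}
K(a,b)=2c_0\bigl|\log|w|^2\bigr|\,\bigl(\Im g(\pi a,b)\bigr)^2+O(P/s).
\end{equation}
Thus $v=\max(-k,0)$ satisfies $v\le P/r_2$, and also $\Delta v\ge v$. By
Claim~1, $v\le P$. The maximum principle then gives $v\le\eta\psi$ for every
$\eta>0$. So $v=0$.
\end{proof}

\begin{claim}{Claim 3}
If $\lambda$ is irrational, then $k$ has a positive lower bound on
$\{\Phi\le1\}$.
\end{claim}

\begin{proof}[Proof of Claim 3]
Suppose that $k$ vanishes at a point of $V^\circ$. By the strong maximum
principle, $K(a,b)$ vanishes identically on the universal cover for some
parallel orthonormal pair. By~\eqref{eq:K}, $\Im g(\pi a,b)=0$ for all parallel
transports $\pi$ of the normal projections. As $\kappa$ is irrational, the
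closure of the holonomy group contains all $e^{it\pi}$. Hence the real span of
the $i\pi$ is a Lie algebra. It is spanned by elements of rank one and acts
irreducibly, so it is $\mathfrak u(n)$. Then $a$ and $b$ are proportional over
$\RR$, a contradiction. Thus $k>0$ on $V^\circ$.

Put $\phi=3-\Phi+\eta\chi$, where $\eta>0$ is so small that $\eta\chi\le1$ on
$\{\Phi\le4\}$. Then $\phi\le0$ on the boundary of this ball. Inside it,
$\Delta\phi\ge\phi$ outside a compact subset of $V^\circ$. Choose $c>0$ with
$k\ge c\phi$ on that compact set. By the maximum principle, $k\ge c\phi$ on the
whole ball.
\end{proof}

Now work in flat coordinates along the complex ray through a point $F$, with
$a$ parallel. The function $u(\zeta)=\zeta\,(\nabla_a'U)(\zeta F)$ depends only
on $|\zeta|$. Therefore $u'(t)=2t\,(\nabla'_a\nabla''_FU)(tF)$ for $t>0$. The
point $tF$ is the center of a flat ball of radius $ct$ on which $\Delta U=U$
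and $|U|\le P$. So $u(t)\to0$ as $t\to\infty$. By Claim~2 and~\eqref{eq:T},
$-u(t)$ tends to multiplication by $a$ as $t\to0$. Hence
$$
a*b=\int_0^\infty 2t\,(\nabla'_a\nabla''_FU)(tF)\,b\,dt .
$$
Applying this to the products $F*a=a/(1-\lambda)$ and $a*a$, we find
$$
\frac{|a|^2-\Re q(a)}{1-\lambda}=\int_0^\infty2t\,K_{tF}(a,F)\,dt .
$$
By Claims~2 and~3, $c(\lambda)\ge0$, and the inequality is strict for irrational
$\lambda$. The real quadratic form $|a|^2-\Re q(a)$ has $F$ in its kernel, so it
is nonnegative on all vectors. Multiplying $a$ by unit scalars gives
$|q(a)|\le|a|^2$.
\end{proof}

\begin{lemma}\label{lem:end}
If $n\ge2$ and $\lambda$ is close to $1$, then $c(\lambda)\ge1/2$.
\end{lemma}

\begin{proof}
The form $\omega=\partial\Phi=g(\cdot,e)/(1-\lambda)$ is analytic at
$\lambda=1$, by Theorem~\ref{thm:chl}. In a chart of Lemma~\ref{lem:chart} we
have $\Phi=\Phi'+\sum c_j\Phi_j$, where $\Phi'$ is a quadratic polynomial on
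$V_0$. The function $\omega(e)=(1-\lambda)\Phi$ is constant for $\lambda=1$.
If this constant were zero, $\Phi$ would converge to a potential of $g_1$ that
is bounded and homogeneous of degree zero. This would be a nonconstant
plurisubharmonic function on $\mathbb P(V)$. So the constant is nonzero. It
follows that, in a small chart, $g+|\omega|^2$ is comparable to
$\hat g=|dy_0|^2+\sum g_j$, uniformly for $\lambda$ near $1$.

Comparing the two expressions of $\nabla$ in the chart gives
$$
\lambda\,a*a=\sum\lambda_j\,a_j*_ja_j+\Gamma(a,a),
$$
where $\Gamma$ is a holomorphic $W'$-equivariant tensor coming from the change
of coordinates. Its $\hat g$-norm is plurisubharmonic. By equivariance this norm
is bounded near the generic points of the mirrors. As for $T$, it is therefore
bounded near $z_0$, uniformly in $\lambda$. Apply $\omega$ to the displayed
formula, and use Lemma~\ref{lem:harnack} for the $W_j$. This gives
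$$
|q(a)|\le C(1-\lambda)\bigl(|a|^2+|\omega(a)|^2\bigr).
$$
By compactness and homogeneity, $|q(b)|\le|b|^2/2$ whenever $g(b,e)=0$ and
$\lambda$ is close to $1$. A vector tangent to a level set has the form
$a=i\tau e+b$, with $\tau$ real and $g(b,e)=0$. Then $q(a)=-\tau^2|e|^2+q(b)$,
and the lemma follows.
\end{proof}

\subsection{The shrinking flow}

\begin{lemma}\label{lem:flow}
For $0\le\lambda<1$ there are diffeomorphisms from
$\{\Phi_0=1\}\cap V^\circ$ onto $\{\Phi_\lambda=1\}\cap V^\circ$, starting at
the identity, such that the pull-backs $\bar g_\lambda$ of the $g_\lambda$
satisfy
\begin{equation}\label{eq:flow}
-\frac2{1-\lambda}\,\bar g_\lambda\le\frac{\partial\bar g_\lambda}{\partial\lambda}
\le-\frac{c(\lambda)}{1-\lambda}\,\bar g_\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Consider the time-dependent field $\Xi=\frac12TF-F/(1-\lambda)$.
By~\eqref{eq:T},
$$
2g(\nabla_a\Xi,b)=g(Ta,b)-\frac{g(a,b)-g(e,a*b)}{1-\lambda}.
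$$
Therefore
$$
(\dot g+\mathcal L_\Xi g)(a,a)=-\frac{|a|^2-\Re q(a)}{1-\lambda}.
$$
Also $\dot\Phi+\Xi\Phi=0$. By Lemma~\ref{lem:harnack}, it only remains to show
that a trajectory of $\Xi$ on $\{\Phi=1\}$ does not reach a mirror, in either
direction of time.

By Lemma~\ref{lem:harnack} and~\eqref{eq:Tbound}, both $|T|$ and $|\nabla\Xi|$
are at most $C(1+|\log r|)$ on bounded sets. Join a point $z$ to a nearest point
$y$ of the mirrors. Near $y$ this segment lies in the factor $\prod V_j$. Rotate
the $j$-th component of its point at distance $s$ from $y$. This gives a loop of
length $O(s)$ on which $r=s$. Its holonomy on $V_j$ is
$e^{\pm2\pi i\lambda_j}$, which differs from $1$ when $\lambda>0$. Since $\Xi$
is single-valued, its $V_j$-components tend to zero as $s\to0$.

Integrating along the segment, we see that the component of $\Xi(z)$ along it is
$O(r(1+|\log r|))$. By the bound on $T$, so is the $\lambda$-derivative of the
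length of the segment. Thus the locally Lipschitz function $r$ satisfies
$|dr/d\lambda|\le Cr(1+|\log r|)$ almost everywhere along a trajectory. So it
stays positive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By~\eqref{eq:flow} the metrics $\bar g_\lambda$ are bi-Lipschitz equivalent.
So they induce complete length metrics $d_\lambda$ on the same space
$\Sigma=\Sigma(W)$, with $d_0=d$ and
$$
\frac{1-\lambda'}{1-\lambda}\,d_\lambda\le d_{\lambda'}\le d_\lambda
\qquad\mbox{for $\lambda\le\lambda'$}.
$$

(i)\ \ We show by induction on $n$ that all the $d_\lambda$ are $\CAT(1)$. For
$n=1$ we have $\Sigma=\RR$, and both (i) and (ii) are clear. Let $n\ge2$. The
cone over $(\Sigma,d_\lambda)$ is the completed universal cover of
$(V^\circ,g_\lambda)$. By Lemma~\ref{lem:chart} and the induction hypothesis, it
is locally $\CAT(0)$ away from the apex. So $d_\lambda$ is locally $\CAT(1)$.
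Also $\Sigma$ is simply connected, since loops can be pushed off the mirrors.

Let $\gamma$ be a loop of $d_{\lambda_0}$-length $L<2\pi$. It is null-homotopic
through loops of bounded length. By Lemma~\ref{lem:end},
$d_\lambda\le C(1-\lambda)^{1/4}d_0$. So $\gamma$ is $d_{\lambda_1}$-shrinkable
for some $\lambda_1\in(\lambda_0,1)$. Let $\lambda_0\le\lambda\le\lambda'$ with
$L(1-\lambda)/(1-\lambda')<2\pi$. If $\gamma$ is $d_{\lambda'}$-shrinkable, then
it is $d_\lambda$-shrinkable, by Lemma~\ref{lem:bow}~(i). Finitely many such
steps lead from $\lambda_1$ to $\lambda_0$. By Lemma~\ref{lem:bow}~(ii),
$d_{\lambda_0}$ is $\CAT(1)$.

(ii)\ \ The function $c(\lambda)$ is upper semicontinuous, and it is positive
almost everywhere by Lemma~\ref{lem:harnack}. Hence $d_\lambda(p,p')<\pi$ for
all $\lambda>0$. Let $v_\lambda$ be the $d_\lambda$-midpoint of $p$ and $p'$.
Closed balls of radius $\pi/2$ are convex in a $\CAT(1)$ space. So $v_\lambda$
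is within $d_\lambda$-distance $\pi/2$ of each of $p,p',u,u'$, and therefore
within $d$-distance $\pi/(2-2\lambda)$. Let $\lambda\to0$. By
Lemma~\ref{lem:shapes}, some point $v$ is within $d$-distance $\pi/2$ of all
four points. This is the required midpoint.
\end{proof}

\end{document}
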